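\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{{|\!|\!|#1|\!|\!|}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Quantum Transport in a Fluctuating Potential]{Transport of a Quantum Particle in a Gaussian Potential Correlated in Space and Time}
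\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Schr\"odinger equation on $\R^d$ with a Gaussian potential having short-range correlations in space and in time, at fixed coupling and for large times. For $d\geq2$ we find the exact asymptotics of the mean square displacement and the limit law of the rescaled position. If the potential is differentiable in time the motion is ballistic, as Rosenbluth predicted in 1992, and the limit law has characteristic function $\cosh(c|\eta|)^{-d/5}$. The competing $t^{9/4}$ law of Golubovi\'c, Feng and Zeng fails for such potentials, but holds for Ornstein--Uhlenbeck potentials. For $d=1$ we find the order of growth, which is $t^{12/5}$ in the differentiable case.
\end{abstract}
\maketitle

\section{Introduction}
A quantum particle in a fluctuating medium obeys the equation
\begin{equation*}
i\partial_t\psi_t=-\tfrac12\Delta\psi_t+V_t\psi_t\quad\text{on }\R^d,\tag{RSE}\label{eq:rse}
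\end{equation*}
where we take for $V$ a centered Gaussian field with covariance
\begin{equation}\label{eq:cov}
\E[V_t(x)V_s(y)]=C(t-s)R(x-y).
\end{equation}
The medium speeds the particle up and at the same time randomizes its direction. The basic transport question is how the mean square displacement $\E\|x\psi_t\|^2$ grows under these two competing effects.

If $V$ is white in time, the averaged density matrix solves a closed equation and the growth is $t^3$ \cite{JK,FLM,HKOS}. With a positive correlation time this equation is lost, and the answer has been disputed. For $C$ and $R$ of Gaussian shape, Golubovi\'c, Feng and Zeng \cite{GFZ} predicted $t^{12/5}$ for $d=1$ and $t^{9/4}$ for $d\geq2$. Rosenbluth \cite{Ros} agreed with the first exponent but argued for $t^2$ when $d\geq2$. Other formal calculations give $t^3$ in one dimension \cite{Hei,KSK}. Accounts of the controversy can be found in \cite[Section 1.1]{HKOS} and in \cite{ADLP}, where simulations of a classical model support Rosenbluth.

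We decide this question for \eqref{eq:rse}, with no weak-coupling limit and no assumption on the initial speed. The answer depends on the behavior of $C$ at the origin. If $C(t)=1-\gamma|t|^\alpha+o(|t|^\alpha)$ with $0<\alpha\leq2$, then
\begin{equation*}
\E\|x\psi_t\|^2\sim c\,t^{1+\frac5{3+\alpha}}\quad(d\geq2),\qquad
\E\|x\psi_t\|^2\asymp t^{2+\frac2{3+\alpha}}\quad(d=1),
\end{equation*}
with an explicit constant $c$ (Theorems \ref{thm:msd} and \ref{thm:one}). The covariance of \cite{GFZ} has $\alpha=2$, so Rosenbluth's exponents are the correct ones. The exponent $9/4$ belongs instead to $\alpha=1$, the Ornstein--Uhlenbeck case. For $d\geq2$ we also identify the limit law of the position (Theorem \ref{thm:law}).

Our starting point is the reduction carried out by Flandoli, Fukuizumi, Grotto and Luongo \cite{FFGL} for a Schr\"odinger equation with a magnetic potential of correlation time $\tau\to0$, on a bounded time interval. They split each random coefficient into its mean and a centered Wiener chaos. The mean enters a closed effective equation. The centered part is removed by perturbing the test function, at the price of terms of higher degree in the field which carry a power of $\tau$. Equation \eqref{eq:rse} has no small parameter, but a particle of momentum $p$ crosses a correlation length in time $1/|p|$, and this time can play the role of $\tau$. Repeating the centering step many times, we obtain an effective generator which for large $r=|p|$ behaves like
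\begin{equation*}
\nu r^{-3}\Delta_{\mathbb S}+Dr^{1-d}\partial_r\,r^{d-2-\alpha}\partial_r ,
\end{equation*}
where $\Delta_{\mathbb S}$ is the Laplacian of the unit sphere. Thus $r^{3+\alpha}$ grows like $t$, the direction is forgotten in time $r^3$, and the spatial diffusivity is of order $r^5$.

Three further ingredients make this reduction valid for all times. Translation covariance gives a bound on the remainder which is uniform in time (Lemma \ref{lem:covariant}). Gaussian interpolation replaces the Markov property, which is not assumed (Lemma \ref{lem:decorrelation}). Finally, at bounded momenta, where the expansion says nothing, a comparison of forward and backward ergodic averages shows that the particle spends a vanishing fraction of its time (Lemma \ref{lem:escape}).

We briefly place this in the literature. For time-dependent potentials, kinetic equations were derived in the weak-coupling limit in \cite{BPR,PV}. At fixed coupling and for Markovian potentials, Pillet \cite{Pil} proved a RAGE theorem, to which Lemma \ref{lem:escape} is related; Kang and Schenker \cite{KS} proved diffusion on the lattice; and Erdo\u gan, Killip and Schlag \cite{EKS} found the growth of Sobolev norms on the circle for small coupling. For $\alpha=2$ the generator above was derived formally for a classical particle in \cite{Ros,BWM}, and \cite{BWM} computes the mean square displacement from it. Bessel processes appear in the simplified Markov models of \cite{SD,CS}. We know of no earlier proof of the transport exponents for \eqref{eq:rse} with a positive correlation time. Among our tools, perturbed test functions go back to \cite{PSV}, repeated centering is a form of the projection method of \cite{Zwa}, stopped Duhamel expansions with Wick pairings are familiar from \cite{ESY}, and the Hilbert space of covariant operators is developed in \cite{BGKS}.

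Section \ref{sec:prelim} contains the assumptions and the main results. The closed equation is derived in Section \ref{sec:closed}, and its generator is computed in Section \ref{sec:generator}. Section \ref{sec:uniform} collects the long-time estimates, and Section \ref{sec:limit} proves the theorems. Well-posedness is treated in Appendix \ref{app}.

\subsection*{Notation}
The scalar product $(\cdot,\cdot)$ of $L^2(\R^d)$ is linear in the second argument. Its norm is $\|\cdot\|$, and $\tn f=(\E\|f\|^2)^{1/2}$. We set $P=-i\nabla$, $E(p)=|p|^2/2$ and $\jb p=(1+|p|^2)^{1/2}$. The class $S^m$ consists of the smooth functions on $\R^d$ with $|\partial^{\mathbf j}\phi(p)|\lesssim\jb p^{m-|\mathbf j|}$ for all $\mathbf j$. \emph{All estimates involving $\phi\in S^m$, including those written with $o(\cdot)$, are uniform on bounded subsets of $S^m$.} An estimate containing $N$ holds for every $N$. Outside the appendix, implicit constants do not depend on time. For a possibly random operator $A$ we write
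\begin{equation*}
[A]^\xi_t=\E(\psi_t,e^{i\xi\cdot x}A\psi_t)\quad(t\geq0),\qquad [A]^\xi_t=0\quad(t<0).
\end{equation*}
We abbreviate $[\phi(P)]^\xi_t$ to $[\phi]^\xi_t$ and omit $\xi$ when it is zero. Finally, $X(t)=1+\sup_{0\leq s\leq t}\tn{x\psi_s}$.

\section{Preliminaries}\label{sec:prelim}
The following assumptions are in force throughout.
\begin{hypothesis}\label{hp}
The initial state $\psi_0\in\mathscr S(\R^d)$ is deterministic and $\|\psi_0\|=1$. The potential is a real centered Gaussian field on $\R\times\R^d$ with covariance \eqref{eq:cov}, where:
\begin{enumerate}
\item $R(x)=\int e^{ik\cdot x}\mu(k)\,dk$ for a nonzero radial Schwartz function $\mu\geq0$, with $\mu(0)>0$ if $d=1$;
\item $C$ is continuous, $|C(t)|\lesssim\jb t^{-N}$, and the Fourier transform of $C$ is everywhere positive;
\item $C(t)=1-\gamma|t|^\alpha+o(|t|^\alpha)$ as $t\to0$, for some $\gamma>0$ and $\alpha\in(0,2]$.
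\end{enumerate}
\end{hypothesis}
Write $R(x)=\varrho(|x|)$ with $\varrho$ even, and set
\begin{equation*}
\beta=3+\alpha,\quad \nu=-\int_0^\infty\frac{\varrho'(u)}u\,du,\quad D=\gamma\int_0^\infty u^\alpha\varrho''(u)\,du,\quad\vartheta=\beta^2D .
\end{equation*}
For $d\geq2$, Fourier inversion gives $\nu=\pi\int_{\{k_1=0\}}k_2^2\,\mu>0$. Likewise $D>0$ for every $d$, because
\begin{equation*}
D=\gamma\,\Gamma(\alpha+1)\sin\frac{\pi\alpha}2\int|k_1|^{1-\alpha}\mu\quad(\alpha<2),\qquad D=2\pi\gamma\int_{\{k_1=0\}}\mu\quad(\alpha=2).
\end{equation*}
\begin{example}\label{ex}
The function $C(t)=e^{-|t/\tau|^\alpha}$ is admissible for all $\alpha\in(0,2]$, since symmetric stable densities are positive. For $\alpha=1$ the potential is an Ornstein--Uhlenbeck process. The covariance $V_0^2\exp(-|x|^2/l^2-t^2/\tau^2)$ of \cite{GFZ} has $\alpha=2$, $\nu=\sqrt\pi V_0^2/l$ and $D=\sqrt\pi V_0^2l/\tau^2$.
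\end{example}
\begin{proposition}\label{prop:wp}
Almost surely, \eqref{eq:rse} has a unique unitary propagator $U(t,s)$, $t,s\in\R$, acting continuously on $\mathscr S(\R^d)$. Every Schwartz seminorm of $\psi_t=U(t,0)\psi_0$ has moments of all orders, locally uniformly in $t$.
\end{proposition}
The proof is in Appendix \ref{app}. To describe the limit, let $Y$ be the diffusion on $[0,\infty)$ with generator
\begin{equation*}
\mathcal B=\vartheta\big(y\partial_y^2+\tfrac d\beta\partial_y\big),
\end{equation*}
that is, $\vartheta/2$ times a squared Bessel process of dimension $2d/\beta$. Unless otherwise indicated, $Y_0=0$. For $\lambda\geq0$ we have \cite[Chapter XI, \S1]{RY}
\begin{equation}\label{eq:besq}
\E_y\,e^{-\lambda Y_t}=\frac{e^{-\lambda y/(1+\vartheta\lambda t)}}{(1+\vartheta\lambda t)^{d/\beta}},\qquad
\E\,e^{-\lambda\int_0^1Y_sds}=\big(\cosh\sqrt{\vartheta\lambda}\big)^{-d/\beta}.
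\end{equation}

\subsection{Main Results}
\begin{theorem}[Mean Square Displacement]\label{thm:msd}
Assume Hypothesis \ref{hp} and $d\geq2$. Then
\begin{equation*}
\lim_{t\to\infty}\frac{\E\|x\psi_t\|^2}{t^{1+5/\beta}}=\frac{2\beta\,\vartheta^{5/\beta}}{(\beta+5)(d-1)\nu}\,\frac{\Gamma((d+5)/\beta)}{\Gamma(d/\beta)} .
\end{equation*}
In particular, $\E\|x\psi_t\|^2\sim\frac{5dD}{(d-1)\nu}\,t^2$ when $\alpha=2$.
\end{theorem}
\begin{theorem}[Limit Law of the Position]\label{thm:law}
Assume Hypothesis \ref{hp} and $d\geq2$, and let $\Lambda_t=t^{(1+5/\beta)/2}$. For every $\eta\in\R^d$,
\begin{equation*}
\lim_{t\to\infty}\E\int e^{i\eta\cdot x/\Lambda_t}|\psi_t(x)|^2dx=\E\exp\Big(-\frac{|\eta|^2}{d(d-1)\nu}\int_0^1Y_s^{5/\beta}ds\Big).
\end{equation*}
When $\alpha=2$ we have $\Lambda_t=t$, and the limit equals $\cosh(c|\eta|)^{-d/5}$ with $c^2=25D/(d(d-1)\nu)$.
\end{theorem}
\begin{theorem}[Dimension One]\label{thm:one}
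Assume Hypothesis \ref{hp} and $d=1$. There are $c_1,c_2>0$ such that, for all sufficiently large $t$,
\begin{equation*}
c_1t^{2+2/\beta}\leq\E\|x\psi_t\|^2\leq c_2t^{2+2/\beta}.
\end{equation*}
\end{theorem}
We do not obtain an asymptotic constant or a limit law for $d=1$.
\begin{remark}
For the covariance of \cite{GFZ} and $d\geq2$, Example \ref{ex} gives $\E\|x\psi_t\|^2\sim\frac{5d}{d-1}(lt/\tau)^2$, whatever the value of $V_0\neq0$. For $\alpha=2$ and $d=2$, our constant is the undamped limit of the formal result \cite[(43)]{BWM}. For $d=3$ it exceeds that of \cite[(47)]{BWM} by a factor $3/2$, because \cite[(45)]{BWM} uses $3$ for the first eigenvalue of $-\Delta_{\mathbb S}$, which is $2$.
\end{remark}

\section{A Closed Equation for the Averaged Dynamics}\label{sec:closed}
\subsection{Covariant operators}
Consider random operators built from finitely many fields whose joint law is invariant under space translations. Such an operator is \emph{covariant} if translating all the fields conjugates it by the same translation. Examples are $V_t$, $\phi(P)$ and $U(t,s)$. Let $\one_z$, $z\in\Z^d$, be the indicator of $z+[0,1)^d$, and set
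\begin{equation*}
\|A\|_2^2=\E\|\one_0A\|_{\mathrm{HS}}^2 .
\end{equation*}
All unbounded operators below act on $\mathscr S(\R^d)$ together with their adjoints. For them, $\|\one_0A\|_{\mathrm{HS}}$ refers to the Hilbert--Schmidt extension of $\one_0A$, and is infinite if there is none.
\begin{lemma}\label{lem:covariant}
Let $A$ be covariant, $U=U(t,s)$ and $c_0=\sum_z\|\one_z\psi_0\|$.
\begin{enumerate}
\item[(i)] $\tn{A\psi_t}\leq c_0\|A\|_2$ for every $t$.
\item[(ii)] If $A$ is bounded, then $\|A^*\|_2=\|U^*AU\|_2=\|A\|_2$.
\item[(iii)] If $\E[AA^*]=g(P)$, then $\|A\|_2^2=(2\pi)^{-d}\int g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $\|AU\|_2=\|A\|_2$. By covariance, $\E\|\one_zA\one_{z'}\|^2_{\mathrm{HS}}$ depends only on $z-z'$, so its sum over either index is $\|A\|_2^2$. This gives (ii). For (i), replace $A$ by $AU(t,0)$ to reduce to $t=0$, and apply Minkowski's inequality in $L^2(\Omega\times\Z^d)$ to
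\begin{equation*}
\|\one_zA\psi_0\|\leq\sum_{z'}\|\one_zA\one_{z'}\|_{\mathrm{HS}}\|\one_{z'}\psi_0\|.
\end{equation*}
For (iii), take an orthonormal basis $(e_j)$ of $L^2((0,1)^d)$ made of test functions. Then $\|A\|_2^2=\sum_j\E\|A^*e_j\|^2=\int g\sum_j|\hat e_j|^2$, and $\sum_j|\hat e_j|^2=(2\pi)^{-d}$ by Parseval's identity.
\end{proof}
Note that (i) requires no independence between $A$ and $\psi_t$.

\subsection{The expansion}
For $|\xi|\leq1$ let $\TT^\xi_\sigma A=e^{i\sigma E(P+\xi)}Ae^{-i\sigma E(P)}$. Equation \eqref{eq:rse} gives
\begin{align}
\frac d{dt}[\phi]^\xi_t&=\big[i(\xi\cdot p+\tfrac12|\xi|^2)\phi\big]^\xi_t+\big[i[V_t,\phi(P)]\big]^\xi_t,\label{eq:first}\\
[A]^\xi_s&=[\TT^\xi_\ell A]^\xi_{s-\ell}+\int_0^\ell\big[i[V_{s-\sigma},\TT^\xi_\sigma A]\big]^\xi_{s-\sigma}d\sigma,\qquad0\leq\ell\leq s.\label{eq:duhamel}
\end{align}
Both hold pathwise before averaging, so $A$ may be random. Fix $t$. Given $\sigma=(\sigma_1,\dots,\sigma_{n-1})\in\R_+^{n-1}$, put $u_j=\sigma_1+\dots+\sigma_{j-1}$, $t_j=t-u_j$ and $|\sigma|=u_n$. Define
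\begin{equation*}
A_1=i[V_t,\phi(P)],\qquad A_{n+1}=i\big[V_{t_{n+1}},\TT^\xi_{\sigma_n}(A_n-\E A_n)\big].
\end{equation*}
The mean $\E A_n$ is a Fourier multiplier independent of $t$, and it vanishes for odd $n$. We denote its symbol by $K^\xi_n(\sigma)\phi$.

Apply \eqref{eq:duhamel} to $A_n-\E A_n$ with $s=t_n$, stopping at time zero if $t_n<\ell$. Since $\psi_0$ is deterministic, no boundary term arises at time zero. Hence, for every $\ell>0$,
\begin{equation}\label{eq:step}
[A_n]^\xi_{t_n}=[K^\xi_n(\sigma)\phi]^\xi_{t_n}+\big[\TT^\xi_\ell(A_n-\E A_n)\big]^\xi_{t_n-\ell}+\int_0^\ell[A_{n+1}]^\xi_{t_{n+1}}d\sigma_n .
\end{equation}

We compute expectations by Wick's theorem. Take a sum of products of Fourier multipliers and fields $V_{t_1},\dots,V_{t_n}$, each field occurring once in each product. Replacing $V_{t_j}$ by $e^{i\kappa_j\cdot x}$ turns it into $e^{i\bar\kappa_n\cdot x}a(P,\kappa)$, where $\bar\kappa_j=\kappa_1+\dots+\kappa_j$. We call $a$ the \emph{amplitude}. The expectation has symbol $\sum_\pi I_\pi(p)$, where $\pi$ runs over the pairings of $\{1,\dots,n\}$ and
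\begin{equation}\label{eq:wick}
I_\pi(p)=\int a(p,\kappa)\prod_{\{j<l\}\in\pi}C(t_j-t_l)\,\mu(k_{jl})\,dk_{jl},\qquad\kappa_j=-\kappa_l=k_{jl}.
\end{equation}
We say that a function $b$ of $\kappa$ has \emph{size} $\Theta$ if $|\partial_\kappa^{\mathbf j}b|\lesssim\Theta\jb\kappa^{c}$ for every $\mathbf j$, with $c$ depending on $\mathbf j$.

Let $a_n$ be the amplitude of $A_n$ with all the centerings omitted. By induction,
\begin{equation}\label{eq:amplitude}
\begin{gathered}
a_n=\exp\Big(ip\cdot\sum_j(u_n-u_j)\kappa_j\Big)\,b_n,\\
b_n=i^n\sum_{e_2,\dots,e_n\in\{0,1\}}(-1)^{e_2+\dots+e_n}\big(\phi(p+q_1)-\phi(p+q_1+\kappa_1)\big)e^{i\Phi_e},
\end{gathered}
\end{equation}
where $q_j=\sum_{l>j}e_l\kappa_l$ and
\begin{equation*}
\Phi_e=\sum_{j<n}\sigma_j\big(p\cdot\xi+q_j\cdot(\bar\kappa_j+\xi)+\tfrac12|\bar\kappa_j+\xi|^2\big).
\end{equation*}
If $\phi\in S^m$, the difference in \eqref{eq:amplitude} has size $\jb p^{m-1}$, by Peetre's inequality. Therefore
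\begin{equation}\label{eq:bn}
|\partial^{\mathbf j}_\kappa b_n|\lesssim\jb p^{m-1}(1+|\sigma|)^{|\mathbf j|}\jb\kappa^c,
\end{equation}
and $\nabla_\xi b_n$ obeys the same bound multiplied by $\jb p|\sigma|$.
\begin{lemma}\label{lem:kernel}
For $m\in\R$, $\phi\in S^m$ and $|\xi|\leq1$,
\begin{equation*}
|K^\xi_n(\sigma)\phi(p)|+|\nabla_\xi K^\xi_n(\sigma)\phi(p)|\lesssim\jb p^{m-1}(1+\jb p|\sigma|)^{-N}.
\end{equation*}
\end{lemma}
\begin{proof}
Say that $\pi$ splits at $j<n$ if $\{1,\dots,j\}$ is a union of pairs. On expanding the centerings, $I_\pi$ receives the coefficient $\prod_{j<n}(1-\one_{\{\pi\text{ splits at }j\}})$. So only pairings that split nowhere contribute. In these every gap $\sigma_j$ is spanned by a pair, and hence some pair $\{j<l\}$ has length $\tau=u_l-u_j\geq|\sigma|/n$.

The exponential in the first line of \eqref{eq:amplitude} depends on $k_{jl}$ through $e^{i\tau p\cdot k_{jl}}$. Integrating by parts in $k_{jl}$, and using \eqref{eq:bn} and the decay of $C$, we get
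\begin{equation*}
|I_\pi(p)|\lesssim\jb p^{m-1}(1+|\sigma|)^{-N}\Big(1+\frac{|p||\sigma|}{1+|\sigma|}\Big)^{-N}.
\end{equation*}
This is the claimed bound. It also absorbs the factor $\jb p|\sigma|$ produced by $\nabla_\xi$.
\end{proof}

\subsection{Estimates of the remainders}
In the next two lemmas we fix $m\geq0$, an integer $M\geq4m+2d+11$ and $r\geq1$. We take $\phi\in S^m$ supported in $\{r/2\leq|p|\leq2r\}$, and $\ell=r^{1/4}$. If $|p|\notin[r/4,4r]$, then $b_n$ vanishes unless $|\kappa|\gtrsim r+|p|$. For $\sigma\in[0,\ell]^{n-1}$, such $p$ therefore contribute $O((r+|p|)^{-N})$ to the Wick integrals.

Let $Z_u$ be the integral of $A_{M+1}$ over $\{\sigma\in[0,\ell]^M:|\sigma|=u\}$ with respect to $du_2\cdots du_M$.
\begin{lemma}\label{lem:remainder}
For $0\leq u\leq M\ell$ we have $\|Z_u\|_2+\|\nabla_\xi Z_u\|_2\lesssim r^{-5/4}$.
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:covariant}(iii) and expand the centerings. After a translation in $p$, $\|Z_u\|_2^2$ becomes a linear combination of integrals \eqref{eq:wick} over pairings of $2M+2$ fields, with amplitude $a_{M+1}(p,\kappa;\sigma)\overline{a_{M+1}(p,-\kappa';\sigma')}$. These are further integrated over $p$ and over $2M-2$ free times in an interval of length $M\ell$. The coefficients depend only on the pairing.

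A pair whose times differ by $\tau$ carries the factor $e^{\pm i\tau p\cdot k}$, where $k$ is its momentum. For $r/4\leq|p|\leq4r$, integration by parts in all these momenta bounds the Wick integral by
\begin{equation*}
r^{2m}\prod_{\text{pairs}}(1+r|\tau|/\ell)^{-2}.
\end{equation*}
At least $M-1$ pairs contain a free time. For each of them, integration over one free time gives $O(\ell/r)$, and integration over the other time, if it is free, gives $O(\ell)$. Thus
\begin{equation*}
\|Z_u\|_2^2\lesssim r^{2m+d}(\ell^2/r)^{M-1}\leq r^{-5}.
\end{equation*}
The gradient in $\xi$ multiplies the bound on the norm by $O(r\ell)$.
\end{proof}
\begin{lemma}\label{lem:decorrelation}
Let $n\leq M$, $\sigma\in[0,\ell]^{n-1}$ and $s=t_n-\ell\geq0$. Then $[\TT^\xi_\ell(A_n-\E A_n)]^\xi_s$ is $O(r^{-N})$, and its gradient in $\xi$ is $O(X(t)r^{-N})$.
\end{lemma}
\begin{proof}
The operator $A=\TT^\xi_\ell A_n$ is affine in each of $V_{t_1},\dots,V_{t_n}$, and $t_j\geq s+\ell$. Displaying the dependence on the potential, set $\Psi(v,v')=(\psi_s[v],e^{i\xi\cdot x}A[v']\psi_s[v])$. Let $V',V''$ be independent copies of $V$, and $V^\lambda=\lambda V+\sqrt{1-\lambda^2}\,V'$. The quantity to be estimated is
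\begin{equation}\label{eq:interpolation}
\E\Psi(V,V)-\E\Psi(V,V')=\int_0^1\E\,\partial_v\partial_{v'}\Psi(V,V^\lambda)[V'',V'']\,d\lambda .
\end{equation}
This is the usual Gaussian interpolation formula; its use here is justified in Appendix \ref{app}.

The derivative in $v'$ is a sum of $n$ terms. In the $j$-th term, $A$ is replaced by its derivative $A^{(j)}$ with respect to the $j$-th field in the direction $G=V''_{t_j}$. Condition on $(V,V',G)$. Since $\E[V''_{t'}\mid G]=C(t_j-t')G$, the derivative of $\psi_s$ is replaced by
\begin{equation*}
\dot\psi=-i\int_0^sC(t_j-t')\,U(s,t')G\psi_{t'}\,dt'.
\end{equation*}
With $\tilde A^{(j)}=(e^{i\xi\cdot x}A^{(j)}e^{-i\xi\cdot x})^*$, the $j$-th term equals
\begin{equation}\label{eq:jterm}
\E(e^{-i\xi\cdot x}\psi_s,A^{(j)}\dot\psi)+\E(\tilde A^{(j)}\dot\psi,e^{i\xi\cdot x}\psi_s).
\end{equation}

Let $B$ be $A^{(j)}$, $\tilde A^{(j)}$, or a first $\xi$-derivative of either. It is covariant and linear in $G$. Conjugation by $e^{i\xi\cdot x}$ merely shifts $p$ in the amplitude, so \eqref{eq:wick}, \eqref{eq:amplitude} and Lemma \ref{lem:covariant}(iii) give $\|B\|_2\lesssim r^{c}$ with $c=c(m,d)$.

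Given $(V,V')$, the integral kernel $b(x,x')$ of $\one_0BU(s,t')$ is a centered Gaussian variable. By the Cauchy--Schwarz inequality and the formula for Gaussian fourth moments, $\E|b(x,x')G(x')|^2\leq3R(0)\E|b(x,x')|^2$. Hence $\|BU(s,t')G\|_2\lesssim\|B\|_2$, and Lemma \ref{lem:covariant}(i) yields
\begin{equation*}
\tn{B\dot\psi}\lesssim r^c\int_\ell^\infty|C(u)|\,du\lesssim r^{-N}.
\end{equation*}
Both claims now follow from \eqref{eq:jterm}. The factor $X(t)$ appears when $\nabla_\xi$ falls on $e^{\pm i\xi\cdot x}\psi_s$.
\end{proof}
\begin{proposition}\label{prop:memory}
Let $m\geq0$, $M\geq4m+2d+11$ and $L\geq1$, and let $\phi\in S^m$ vanish on $\{|p|\leq L\}$. For all $t\geq0$ and $|\xi|\leq1$,
\begin{equation*}
\frac d{dt}[\phi]^\xi_t=\big[i(\xi\cdot p+\tfrac12|\xi|^2)\phi\big]^\xi_t+\sum_{n=2}^M\int_{\R_+^{n-1}}[K^\xi_n(\sigma)\phi]^\xi_{t-|\sigma|}d\sigma+\mathcal R^\xi_t,
\end{equation*}
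where $|\mathcal R^\xi_t|\lesssim1/L$ and $|\nabla_\xi\mathcal R^\xi_t|\lesssim X(t)/L$.
\end{proposition}
\begin{proof}
Decompose $\phi$ dyadically into pieces at scales $r\geq\max(1,L/2)$. The pieces are bounded in $S^m$, and their sum converges in $S^{m+1}$. By Proposition \ref{prop:wp} and Lemma \ref{lem:kernel}, it suffices to prove the statement for each piece, with $1/r$ in place of $1/L$.

Insert \eqref{eq:step} for $n=1,\dots,M$ into \eqref{eq:first}, with $\ell=r^{1/4}$. The terms containing $\TT^\xi_\ell$ are controlled by Lemma \ref{lem:decorrelation}. The final term is $\int_0^{M\ell}[Z_u]^\xi_{t-u}du$, which is controlled by Lemmas \ref{lem:covariant}(i) and \ref{lem:remainder}. By Lemma \ref{lem:kernel}, applied in $S^0$ to $r^{-m}$ times the piece, extending the remaining integrals from $[0,\ell]^{n-1}$ to $\R_+^{n-1}$ costs $O(r^m\ell^{-N})$. For the gradient it costs $X(t)$ times as much.
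\end{proof}

\section{The Effective Generator}\label{sec:generator}
For $M\geq4$ define
\begin{equation*}
\LL_n\phi=\int_{\R_+^{n-1}}K^0_n(\sigma)\phi\,d\sigma,\qquad\LL=\sum_{n=2}^M\LL_n,\qquad\mathcal A=Dr^{1-d}\partial_r\,r^{d-2-\alpha}\partial_r ,
\end{equation*}
where now $r=|p|$. Note that $\LL1=0$, and that $|\LL_n\phi|\lesssim\jb p^{m-n}$ for $\phi\in S^m$ by Lemma \ref{lem:kernel}.
\begin{proposition}\label{prop:generator}
Let $m\geq0$ and $\phi\in S^m$. As $r\to\infty$:
\begin{enumerate}
\item[(i)] if $d\geq2$, then $\LL\phi=\nu r^{-3}\Delta_{\mathbb S}\phi+O(r^{m-\beta})$;
\item[(ii)] if $\phi$ is radial or $d=1$, then $\LL\phi=\mathcal A\phi+o(r^{m-\beta})$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\beta\leq5$, only $\LL_2$ and $\LL_4$ matter. By Lemma \ref{lem:kernel}, up to errors $O(r^{-N})$ we may restrict to $\sigma\in[0,1]^{n-1}$ and assume that $\phi$ vanishes on the unit ball. If $d=1$, the values of $\phi$ on the half-line opposite to $p$ enter \eqref{eq:amplitude} only when $|\kappa|\gtrsim r$. In that case we may therefore assume that $\phi$ is even.

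For radial $\phi=f(E)$ we shall use the divided differences
\begin{equation*}
f_n(p,\kappa)=f[E(p),E(p+\bar\kappa_1),\dots,E(p+\bar\kappa_n)].
\end{equation*}
Each is an average of $f^{(n)}/n!$ over convex combinations of its arguments. By Peetre's inequality, $\partial_p^{\mathbf j}f_n$ has size $\jb p^{m-2n-|\mathbf j|}$.

\emph{Step 1: the term $\LL_2$.} Put $\omega=E(p+k)-E(p)$. From \eqref{eq:amplitude},
\begin{equation*}
\LL_2\phi=\int_\R C(s)J(s)\,ds,\qquad J(s)=\int\mu(k)\cos(s\omega)\big(\phi(p+k)-\phi(p)\big)dk.
\end{equation*}
As $\mu$ is even, $J(s)=\int\mu(k)e^{isp\cdot k}b(k)\,dk$ with
\begin{equation*}
b(k)=\tfrac12\sum_\pm e^{\pm is|k|^2/2}\big(\phi(p\pm k)-\phi(p)\big).
\end{equation*}
For $|s|\leq1$, Taylor's formula shows that $b-\frac12(k\cdot\nabla)^2\phi-\frac{is}2|k|^2k\cdot\nabla\phi$ has size $r^{m-4}\jb{rs}^3$. Hence $J=J_0+O(r^{m-4}\jb{rs}^{-N})$, where
\begin{equation*}
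J_0(s)=-\tfrac12\nabla_p\cdot\big((\nabla^2R)(sp)\nabla\phi(p)\big)=O(r^{m-2}\jb{rs}^{-N}).
\end{equation*}
The matrix $(\nabla^2R)(sp)$ has the eigenvalue $\varrho''(sr)$ along $p$ and $\varrho'(sr)/(sr)$ on $p^\perp$. Since $\int_\R\varrho''=0$, we get $\int_\R J_0\,ds=\nu r^{-3}\Delta_{\mathbb S}\phi$. Together with $|C(s)-1|\lesssim|s|^\alpha$, this proves (i) for $\LL_2$.

If $\phi$ is radial, then $\int_{-1}^1J\,ds=2\int\mu(k)\sin(\omega)f_1(p,k)\,dk=O(r^{-N})$, by integration by parts in $k$. Consequently
\begin{equation*}
\LL_2\phi=\int_{-1}^1(C(s)-1)J(s)\,ds+O(r^{-N})=-\gamma\int_\R|s|^\alpha J_0(s)\,ds+o(r^{m-\beta}).
\end{equation*}
Here $J_0=-\frac12r^{1-d}\partial_r(r^{d-1}\varrho''(sr)\partial_r\phi)$, so the main term is $\mathcal A\phi$. This proves (ii) for $\LL_2$.

\emph{Step 2: the term $\LL_4$ on radial functions.} We claim that
\begin{equation}\label{eq:L4}
\LL_4\phi=O(r^{m-4-\alpha})\qquad\text{for radial }\phi.
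\end{equation}
By the proof of Lemma \ref{lem:kernel}, replacing $C$ by $1$ changes $K_4^0(\sigma)\phi$ by $O(|\sigma|^\alpha r^{m-1}(1+r|\sigma|)^{-N})$ on $[0,1]^3$. The integral of this error is $O(r^{m-4-\alpha})$. We may thus replace $V$ by a time-independent Gaussian field $G$ with covariance $R$, for which energy is conserved. Write $\GG=i[G,\cdot]$, $Q=1-\E$ and $\TT=\TT^0$. It remains to estimate the symbol of
\begin{equation*}
I=\int_{[0,1]^3}\E\,\GG\TT_{\sigma_3}\GG\TT_{\sigma_2}Q\GG\TT_{\sigma_1}\GG\phi(P)\,d\sigma .
\end{equation*}
Let $F_0=\phi(P)$, and let $F_n$ denote the $n$-linear expression in $G$ with amplitude $f_n$. The recursion defining divided differences reads $[E(P),F_n]+[G,F_{n-1}]=0$. Therefore
\begin{equation}\label{eq:static}
\TT_s\GG F_{n-1}=-\partial_s\TT_sF_n .
\end{equation}
These are identities between amplitudes symmetrized in $\kappa_1,\dots,\kappa_n$, and we use them only inside Wick sums.

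Apply \eqref{eq:static} to integrate in $\sigma_1$, then in $\sigma_2$. Next write $QF_2=F_2-\E F_2$, and integrate the term with $F_2$ in $\sigma_3$. The endpoints $\sigma_j=0$ give
\begin{equation}\label{eq:endpoints}
\E\,\GG F_3-\int_0^1\E\,\GG\TT_{\sigma_3}\GG(\E F_2)\,d\sigma_3 .
\end{equation}
At an endpoint $\sigma_j=1$, every pairing has a pair spanning the $j$-th gap. This follows from parity for $j=1,3$, and from the presence of $Q$ for $j=2$. Integration by parts in the momentum of that pair shows that these endpoints contribute $O(r^{-N})$.

The first term of \eqref{eq:endpoints} is $-i[E(P),\E F_4]=0$. The multiplier $\E F_2$ has its symbol in $S^{m-4}$, so the second term is $O(r^{m-6})$, again by the proof of Lemma \ref{lem:kernel}. This proves \eqref{eq:L4}, and hence (ii).

\emph{Step 3: the term $\LL_4$ in general.} Fix $p$, and subtract from $\phi$ the linear function $p'\mapsto\nabla\phi(p)\cdot p'$. The difference in \eqref{eq:amplitude} then has size $r^{m-2}$. The proof of Lemma \ref{lem:kernel} gives
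\begin{equation*}
\LL_4\phi(p)=\mathbf b(p)\cdot\nabla\phi(p)+O(r^{m-5}),\qquad\mathbf b_j=\LL_4p_j .
\end{equation*}
By invariance under $O(d)$, the vector $\mathbf b(p)$ is parallel to $p$. Taking $\phi=E$ and using \eqref{eq:L4}, we find $|\mathbf b|\lesssim r^{-3-\alpha}+r^{-4}$. Thus $\LL_4\phi=O(r^{m-4-\alpha}+r^{m-5})=O(r^{m-\beta})$, which completes the proof of (i).
\end{proof}

\section{Uniform Estimates}\label{sec:uniform}
\subsection{Escape from bounded momenta}
\begin{lemma}\label{lem:escape}
For every $f\in C_c^\infty(\R^d)$ with $0\leq f\leq1$, we have $\frac1T\int_0^T[f]_t\,dt\to0$ as $T\to\infty$.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $O_t=U(0,t)f(P)U(t,0)$ and $O^\pm_T=\frac1T\int_0^TO_{\pm t}\,dt$. Consider the curve $t\mapsto\one_0O_t$ in the Hilbert space $L^2(\Omega;\mathrm{HS})$. By Lemma \ref{lem:covariant}(ii) and stationarity in time, the scalar product of two of its points depends only on the time difference. The curve is weakly continuous and has constant norm, so it is continuous.

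By von Neumann's ergodic theorem, $O_T^+$ and $O_T^-$ converge in $\|\cdot\|_2$ to the \emph{same} limit. Since $0\leq O_T^\pm\leq1$, there are a sequence $T_n\to\infty$ and a bounded random operator $\bar O$ such that, almost surely,
\begin{equation}\label{eq:twosided}
\lim_nO^+_{T_n}=\lim_nO^-_{T_n}=\bar O\quad\text{in the strong operator topology.}
\end{equation}
Moreover $\E O_T^+$ commutes with translations, so $\E O_T^+=g_T(P)$. The functions $g_T$ converge in $L^2(\R^d)$ to some $g$, and $\E\bar O=g(P)$. It suffices to show that $g=0$.

\emph{Step 2.} Fix $t_0$, and let $h_t(x)=C(t-t_0)R(x)$. This is the covariance of $V$ with $V_{t_0}(0)$. By the Cameron--Martin theorem, $V+\lambda h$ and $V$ have equivalent laws. So the two limits in \eqref{eq:twosided} exist and coincide almost surely for $V+\lambda h$ as well.

Let $U^\lambda$ be the propagator for $V+\lambda h$. Since $\int\|h_t\|_\infty dt<\infty$, the limits
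\begin{equation*}
W_\pm=\lim_{t\to\pm\infty}U^\lambda(0,t)U(t,0)=1+i\lambda\int_0^{\pm\infty}U(0,t)h_tU(t,0)\,dt+O(\lambda^2)
\end{equation*}
exist in operator norm. The two ergodic limits for $V+\lambda h$ are $W_\pm\bar OW_\pm^*$. Equate them and let $\lambda\to0$ along a sequence. We find that, almost surely and for every rational $t_0$,
\begin{equation*}
\int_\R C(t-t_0)\,\big[U(0,t)R(x)U(t,0),\bar O\big]\,dt=0 .
\end{equation*}
Each matrix element of this commutator is a bounded continuous function of $t$, and its convolution with $C$ vanishes. The Fourier transform of $C$ has no zeros, so by Wiener's Tauberian theorem the translates of $C$ span a dense subspace of $L^1(\R)$. The matrix elements therefore vanish identically. In particular $[R(x),\bar O]=0$.

Taking expectations gives $[R(x),g(P)]=0$, that is, $\mu(k)(g(p+k)-g(p))=0$ for almost every $(p,k)$. So $g\in L^2$ is invariant under a nonzero translation, and $g=0$.
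\end{proof}

\subsection{Moments and the effective equation}
From now on $T\geq1$ is a time horizon tending to infinity, and $w=T^{1/\beta}$.
\begin{lemma}\label{lem:moments}
Let $m\geq0$, and let $g$ be a locally bounded function with $g(p)=o(|p|^m)$ at infinity. Then
\begin{equation*}
\sup_{0\leq t\leq T}\tn{\jb P^m\psi_t}\lesssim w^m,\qquad\int_0^T\tn{g(P)\psi_t}\,dt=o(Tw^m).
\end{equation*}
\end{lemma}
\begin{proof}
When the memory term of Proposition \ref{prop:memory} is integrated over $[0,t]$, it becomes
\begin{equation}\label{eq:integrated}
\int_0^t\Big[\sum_{n=2}^M\int_{|\sigma|\leq t-s}K^\xi_n(\sigma)\phi\,d\sigma\Big]^\xi_sds .
\end{equation}
By Lemma \ref{lem:kernel}, for $\phi\in S^m$ the omitted tails satisfy
\begin{equation}\label{eq:tail}
\int_{|\sigma|>u}\big(|K^\xi_n(\sigma)\phi|+|\nabla_\xi K^\xi_n(\sigma)\phi|\big)d\sigma\lesssim\jb p^{m-2}(1+u)^{-2},\qquad u\geq0.
\end{equation}
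Put $\mathcal M_m=\sup_{0\leq t\leq T}[\jb p^m]_t$, which is finite by Proposition \ref{prop:wp}. For $m\geq\beta$, take $\xi=0$ and a radial $\phi\in S^m$ that vanishes on the unit ball and equals $|p|^m$ for $|p|\geq2$. Proposition \ref{prop:generator}(ii) gives $|\LL\phi|\lesssim\jb p^{m-\beta}$. By Proposition \ref{prop:memory} and Jensen's inequality,
\begin{equation*}
\mathcal M_m\lesssim T+T\mathcal M_{m-\beta}+\mathcal M_{m-2}\lesssim T\mathcal M_m^{1-\beta/m}+\mathcal M_m^{1-2/m}.
\end{equation*}
Hence $\mathcal M_m\lesssim w^m$ for $m\geq\beta$, and then for all $m\geq0$. This is the first claim. For the second, given $\epsilon>0$ write $|g|\leq\epsilon\jb p^m+c_\epsilon f_\epsilon$ with $f_\epsilon$ as in Lemma \ref{lem:escape}, and apply that lemma to $f_\epsilon^2$.
\end{proof}
We now fix $M=2d+43$, which is admissible for all $m\leq8$. We write $[x_j\phi]_t=\E(x_j\psi_t,\phi(P)\psi_t)$.
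\begin{proposition}\label{prop:effective}
Let $2\leq m\leq8$, $\phi\in S^m$ and $|\xi|\lesssim1/T$. As $T\to\infty$, uniformly in $0\leq t\leq T$,
\begin{align}
[\phi]^\xi_t-[\phi]^\xi_0&=\int_0^t[(i\xi\cdot p+\LL)\phi]^\xi_s\,ds+o(T)+O(w^{m-2}),\label{eq:eff1}\\
[x_j\phi]_t-[x_j\phi]_0&=\int_0^t\big([p_j\phi]_s+[x_j\LL\phi]_s\big)ds\notag\\
&\qquad+O(Tw^{m-2})+X(T)\big(o(T)+O(w^{m-2})\big).\label{eq:eff2}
\end{align}
\end{proposition}
\begin{proof}
We use the bounds $|[g]^\xi_s|\leq\tn{g(P)\psi_s}$ and $|[x_jg]_s|\leq X(T)\tn{g(P)\psi_s}$, together with Lemma \ref{lem:moments}. Split $\phi=\phi_<+\phi_>$ by a smooth cutoff at $|p|\sim L$. Then $\phi_>$ vanishes for $|p|\leq L$ and is bounded in $S^m$ uniformly in $L$.

For $\phi_>$, integrate Proposition \ref{prop:memory} in time. The remainder contributes $O(T/L)$, and the term with $|\xi|^2$ contributes $O(w^m/T)=O(w^{m-2})$. By \eqref{eq:tail}, removing the restriction on $\sigma$ in \eqref{eq:integrated} costs $O(w^{m-2})$, and replacing $K_n^\xi$ by $K_n^0$ costs $O(|\xi|Tw^{m-2})$.

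For $\phi_<$ with $L$ fixed, the left side of \eqref{eq:eff1} is bounded. The integral is $o(T)$, because $p\phi_<$ and $\LL\phi_<$ decay rapidly. Letting $T\to\infty$ and then $L\to\infty$ proves \eqref{eq:eff1}.

For \eqref{eq:eff2}, apply $-i\partial_{\xi_j}$ at $\xi=0$ to the integrated identity for $\phi_>$. The term in which the derivative falls on $K^\xi_n$ is $O(Tw^{m-2})$, by \eqref{eq:tail} with $u=0$. The remainder, the tails and the contribution of $\phi_<$ are estimated as before, with an extra factor $X(T)$.
\end{proof}

\section{Passage to the Limit}\label{sec:limit}
Let $\hat r$ be a smooth positive radial function equal to $|p|$ for $|p|\geq1$, and let $y(p)=\hat r^\beta/T$. For $d\geq2$ the length scale is
\begin{equation}\label{eq:scales}
\Lambda=\Lambda_T=(Tw^5)^{1/2}=w^{4+\alpha/2}=Tw^{1-\alpha/2}\geq T .
\end{equation}

\subsection{The limit law}
Fix $\eta$, and put $\xi=\eta/\Lambda$. For $0\leq t\leq1$, define complex measures on $[0,\infty)$ by $\mm^T_t(F)=[F(y)]^\xi_{tT}$. Let
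\begin{equation*}
q(y)=\frac{|\eta|^2y^{5/\beta}}{d(d-1)\nu}.
\end{equation*}
We also allow $d=1$, in which case we take $\eta=0$ and $q=0$.
\begin{proposition}\label{prop:FK}
For $0\leq t\leq1$ and every continuous $F$ of polynomial growth,
\begin{equation*}
\lim_{T\to\infty}\mm^T_t(F)=\E\Big[F(Y_t)\exp\Big(-\int_0^tq(Y_s)\,ds\Big)\Big].
\end{equation*}
\end{proposition}
\begin{proof}
\emph{Step 1: the perturbed test function.} Let $F(y)=e^{-\lambda y}$ with $\lambda\geq0$, and $\phi_0=F(y(p))$. Uniformly in $T$, the function $\phi_0$ is bounded in $S^0$, and $T(\phi_0-1)$ is bounded in $S^\beta$. Define
\begin{equation*}
\phi_1=\frac{i\,\hat r^3\,\xi\cdot p}{(d-1)\nu}\,\phi_0,\qquad
\phi_2=-\frac{\hat r^6\big((\xi\cdot p)^2-|\xi|^2|p|^2/d\big)}{2d(d-1)\nu^2}\,\phi_0,
\end{equation*}
with $\phi_1=\phi_2=0$ if $d=1$. Then $\Lambda\phi_1$ is bounded in $S^4$, and $\Lambda^2\phi_2$ is bounded in $S^8$.

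Spherical harmonics of degrees one and two have eigenvalues $-(d-1)$ and $-2d$. Hence, for $r\geq1$,
\begin{gather*}
T\mathcal A\phi_0=(\mathcal BF)(y),\qquad\nu r^{-3}\Delta_{\mathbb S}\phi_1+i\xi\cdot p\,\phi_0=0,\\
T\big(\nu r^{-3}\Delta_{\mathbb S}\phi_2+i\xi\cdot p\,\phi_1\big)=-(qF)(y).
\end{gather*}
By Proposition \ref{prop:generator} and \eqref{eq:scales},
\begin{multline*}
\big|T(i\xi\cdot p+\LL)(\phi_0+\phi_1+\phi_2)-(\mathcal BF-qF)(y)\big|\\
\lesssim g(p)+w^{\alpha/2-1}\jb p^{1-\alpha}+w^{-5}\jb p^{5-\alpha}+w^{-9-\alpha/2}\jb p^9 ,
\end{multline*}
where $g$ is bounded, independent of $T$, and tends to zero at infinity. The four terms come from $\LL\phi_0$, $\LL\phi_1$, $\LL\phi_2$ and $i\xi\cdot p\,\phi_2$. By Lemma \ref{lem:moments}, the contribution of each has time average $o(1)$ over $[0,T]$. For the second term we use $\jb p^{1-\alpha}=o(|p|^{1-\alpha/2})$.

Apply \eqref{eq:eff1} to $T(\phi_0-1)$, $\Lambda\phi_1$ and $\Lambda^2\phi_2$, and divide by $T$, $\Lambda$ and $\Lambda^2$ respectively. The errors are then $o(1)$. Add the identity \eqref{eq:first} for $\phi=1$, integrated in time. On $[0,T]$ we have $[\phi_1]^\xi_s=O(w^{-\alpha/2})$ and $[\phi_2]^\xi_s=O(w^{-\alpha})$. We conclude that, uniformly in $t\in[0,1]$,
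\begin{equation}\label{eq:limit}
\mm^T_t(F)=1+\int_0^t\mm^T_s(\mathcal BF-qF)\,ds+o(1).
\end{equation}

\emph{Step 2: compactness.} By Lemma \ref{lem:moments}, $\int(1+y)^n\,d|\mm^T_t|\lesssim1$ for every $n$. By \eqref{eq:limit}, the Laplace transforms of the $\mm^T_t$ are asymptotically equicontinuous in $t$. So every sequence $T\to\infty$ has a subsequence along which $\mm^T_t(F)\to\mm_t(F)$, for all $t$ and all continuous $F$ of polynomial growth. The measures $\mm_t$ obey the same moment bounds, and they satisfy \eqref{eq:limit} without error.

\emph{Step 3: identification.} Let $\Pi_t$ be the semigroup of $Y$. By \eqref{eq:besq}, it maps exponentials to multiples of exponentials. We may therefore differentiate $s\mapsto\mm_s(\Pi_{t-s}F)$, and we obtain
\begin{equation}\label{eq:mild}
\mm_t(F)=\Pi_tF(0)-\int_0^t\mm_s(q\,\Pi_{t-s}F)\,ds .
\end{equation}
By uniqueness of Laplace transforms and the moment bounds, \eqref{eq:mild} extends to all Borel functions $F$ of polynomial growth.

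For such $F$, the function $F_t(y)=\E_y[F(Y_t)e^{-\int_0^tq(Y_s)ds}]$ satisfies $F_t=\Pi_tF-\int_0^t\Pi_s(qF_{t-s})\,ds$. Evaluate $\int_0^t\mm_s(qF_{t-s})\,ds$ once by this equation and once by \eqref{eq:mild}. The two double integrals coincide, which leaves
\begin{equation*}
\int_0^t\mm_s(q\,\Pi_{t-s}F)\,ds=\int_0^t\Pi_s(qF_{t-s})(0)\,ds=\Pi_tF(0)-F_t(0).
\end{equation*}
Hence $\mm_t(F)=F_t(0)$ for every subsequential limit.
\end{proof}
\begin{proof}[Proof of Theorem \ref{thm:law}]
Take $F=1$ and $t=1$ in Proposition \ref{prop:FK}. When $\alpha=2$, use the second formula in \eqref{eq:besq}.
\end{proof}

\subsection{The mean square displacement}
\begin{proof}[Proof of Theorem \ref{thm:msd}]
Let $\chi_j=\hat r^3p_j/((d-1)\nu)\in S^4$. By Proposition \ref{prop:generator}(i), $\LL\chi_j=-p_j+O(\jb p^{1-\alpha})$. Lemma \ref{lem:moments} and \eqref{eq:scales} give, for $t\leq T$,
\begin{equation*}
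|[x_j\chi_j]_t|+\int_0^T\big|[x_j(\LL\chi_j+p_j)]_s\big|\,ds=X(T)\,o(\Lambda).
\end{equation*}
By \eqref{eq:rse}, $\frac d{dt}\E\|x\psi_t\|^2=2\operatorname{Re}\sum_j[x_jp_j]_t$. Apply \eqref{eq:eff2} to $\chi_j$ and sum over $j$. Uniformly in $t\leq T$, this yields
\begin{equation*}
\E\|x\psi_t\|^2=\frac2{(d-1)\nu}\int_0^t[\hat r^5]_s\,ds+o(\Lambda^2)+X(T)\,o(\Lambda).
\end{equation*}
The integral is $O(Tw^5)=O(\Lambda^2)$. Taking the supremum over $t$, we first deduce that $X(T)\lesssim\Lambda$. The whole error is therefore $o(\Lambda^2)$. Proposition \ref{prop:FK} with $\eta=0$ and dominated convergence now give
\begin{equation*}
\lim_{T\to\infty}\Lambda^{-2}\,\E\|x\psi_T\|^2=\frac2{(d-1)\nu}\int_0^1\E Y_t^{5/\beta}\,dt .
\end{equation*}
By \eqref{eq:besq}, $Y_t$ has the gamma law with shape $d/\beta$ and scale $\vartheta t$. Evaluating the integral gives the stated constant.
\end{proof}

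\subsection{Dimension one}
\begin{proof}[Proof of Theorem \ref{thm:one}]
Since $\|x\psi_t\|\leq\|x\psi_0\|+\int_0^t\|P\psi_s\|\,ds$, Lemma \ref{lem:moments} gives $X(T)\lesssim Tw$. This is the upper bound.

Suppose that the lower bound fails. Then $\tn{x\psi_{T/2}}=o(Tw)$ along a sequence $T\to\infty$. For $\theta\in C_c^\infty(\R\setminus\{0\})$, whose variable we call $\zeta$, put
\begin{equation*}
\mathfrak n^T_t(\eta,\theta)=[\theta(p/w)]^{\eta/(Tw)}_{tT},\qquad0\leq t\leq1 .
\end{equation*}
This is bounded by $\|\theta\|_\infty$. By the upper bound, it is Lipschitz in $\eta$ uniformly in $T$. The functions $T\theta(p/w)$ are bounded in $S^\beta$, so \eqref{eq:eff1} and Proposition \ref{prop:generator}(ii) give
\begin{equation*}
\mathfrak n^T_t(\eta,\theta)=\mathfrak n^T_0(\eta,\theta)+\int_0^t\mathfrak n^T_s(\eta,i\eta\zeta\theta+\mathcal A\theta)\,ds+o(1).
\end{equation*}
Along a subsequence, $\mathfrak n^T$ therefore converges to a limit $\mathfrak n$ which is continuous in $(t,\eta)$. Its inverse Fourier transform in $\eta$ is a distribution $f_t(z,\zeta)$, continuous in $t$, which solves
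\begin{equation*}
\partial_tf+\zeta\partial_zf=D\,\partial_\zeta\big(|\zeta|^{-1-\alpha}\partial_\zeta f\big),\qquad0<t<1,\ \zeta\neq0 .
\end{equation*}
By H\"ormander's theorem \cite{Hor}, an operator $X_1^2+X_0$ is hypoelliptic if the smooth vector fields $X_0,X_1$ and their brackets span the tangent space at every point. Here $X_1$ is a nonvanishing multiple of $\partial_\zeta$, and $X_0=-\partial_t-\zeta\partial_z$ modulo $\partial_\zeta$, so the condition holds. Hence $f_{1/2}$ is a smooth function on $\{\zeta\neq0\}$.

On the other hand, our assumption implies that $\mathfrak n_{1/2}(\eta,\cdot)$ does not depend on $\eta$. Thus $f_{1/2}$ is supported in $\{z=0\}$, and being smooth it vanishes. But Proposition \ref{prop:FK} gives $\mathfrak n_{1/2}(0,\theta)=\E\,\theta(Y_{1/2}^{1/\beta})$ for even $\theta$, and $Y_{1/2}>0$ almost surely. This is a contradiction.
\end{proof}

\appendix
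\section{Well-Posedness and Dependence on the Potential}\label{app}
Fix $T$. Let $\mathcal X_n$ be the separable Banach space of real functions $v$ on $[-T,T]\times\R^d$ whose $x$-derivatives of order at most $n$ are continuous and $o(|x|)$ at infinity, uniformly in $t$. Its norm is $|v|_n=\max_{|\mathbf j|\leq n}\sup|\partial_x^{\mathbf j}v|/\jb x$. Let $\Sigma^n$ be the space with norm $\sum_{|\mathbf i|+|\mathbf j|\leq n}\|x^{\mathbf i}\partial^{\mathbf j}f\|$.

\begin{proof}[Proof of Proposition \ref{prop:wp}]
The increments of each $\partial_x^{\mathbf j}V$ have variance $O(|t-s|^\alpha+|x-y|^2)$. By Kolmogorov's criterion these fields are continuous, and their suprema over $[-T,T]\times[0,1]^d$ have all moments. Stationarity and the Borel--Cantelli lemma give $V\in\mathcal X_n$ almost surely. By Fernique's theorem, $\E e^{c|V|_n}<\infty$ for all $c$.

Let $v\in\bigcap_n\mathcal X_n$, and suppose first that $v$ has compact support in $x$. The Dyson series then defines a unitary propagator $U^v$ acting on every $\Sigma^n$. For $|\mathbf i|+|\mathbf j|\leq n$, the commutator $[-\frac12\Delta+v,x^{\mathbf i}\partial^{\mathbf j}]$ maps $\Sigma^n$ to $L^2$ with norm $O(1+|v|_n)$. Indeed, each term containing $v$ loses at least one derivative and gains at most one power of $x$. Gr\"onwall's lemma yields
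\begin{equation}\label{eq:A1}
\|U^v(t,s)\|_{\Sigma^n\to\Sigma^n}\leq c\,e^{c|v|_n},\qquad c=c(n,T).
\end{equation}
Moreover,
\begin{equation}\label{eq:A2}
U^v(t,s)-U^{v'}(t,s)=-i\int_s^tU^v(t,t')(v-v')_{t'}U^{v'}(t',s)\,dt',
\end{equation}
and multiplication by $v-v'$ maps $\Sigma^{n+1}$ to $\Sigma^n$ with norm $O(|v-v'|_n)$.

A general $v$ is the limit in every $\mathcal X_n$ of its smooth cutoffs. By \eqref{eq:A1} and \eqref{eq:A2} the corresponding propagators converge, and both formulas pass to the limit. Uniqueness follows from conservation of the $L^2$ norm. The moment bounds follow from \eqref{eq:A1}.
\end{proof}

It remains to justify \eqref{eq:interpolation}. By \eqref{eq:A1} and \eqref{eq:A2}, for $n$ large the functional $\Psi(v,v')$ is twice continuously differentiable with respect to the norm of $\mathcal X_n\times\mathcal X_n$. It is bounded, together with these derivatives, by $c\,e^{c(|v|_n+|v'|_n)}$. For a finite-dimensional Gaussian field, \eqref{eq:interpolation} follows from Gaussian integration by parts. The partial sums of a Karhunen--Lo\`eve expansion of $V$ are conditional expectations of $V$. They therefore converge almost surely in $\mathcal X_n$, with uniformly bounded exponential moments, and \eqref{eq:interpolation} passes to the limit.

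\end{document}
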